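\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\fl}{\operatorname{fl}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{lema}[defi]{Lemma}
\newtheorem{remark}[defi]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[]{The one-phase free boundary problem for fully nonlinear nonlocal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nonlocal Bernoulli problem
$$
\I u=0\quad\mbox{in } \{u>0\},\qquad u/d^s=A(\nu)\quad\mbox{on } \partial\{u>0\},
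$$
where $\I$ is a uniformly elliptic Bellman--Isaacs operator of any order $2s\in(0,2)$, built on symmetric stable kernels. We prove that flat free boundaries and Lipschitz free boundaries of viscosity solutions are $C^{1,\alpha}$, and that the exterior problem around a set which is star-shaped with respect to a ball has a unique classical solution. The operator need not be convex or concave, and the kernels are only measurable. The proofs use barriers that blow up at the boundary, and require no extension problem, energy or monotonicity formula.
\end{abstract}

\maketitle

\section{Introduction.}

This paper concerns the regularity of the free boundary in the one-phase problem, when the diffusion is both nonlocal and fully nonlinear.

Let $N\ge2$ and $s\in(0,1)$. Given an operator $\I$ of order $2s$, the problem asks for a function $u\ge0$ on $\R^N$ such that
\begin{equation}\label{eq}
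\left\{\begin{array}{rll}
\I u&=0&\mbox{in } \{u>0\}\cap B_1,\\
u/d^s&=A(\nu)&\mbox{on } \partial\{u>0\}\cap B_1.
\end{array}\right.
\end{equation}
Here $d$ is the distance to the free boundary $\partial\{u>0\}$, $\nu$ is the inner unit normal, and $A$ is a given positive function on the sphere.

The second-order problem goes back to Alt and Caffarelli~\cite{AC}. Its nonvariational theory, due to Caffarelli~\cite{C}, has three parts: Lipschitz free boundaries are $C^{1,\alpha}$, so are flat ones, and solutions can be constructed by Perron's method. The regularity theorems were later extended to fully nonlinear operators, see Feldman~\cite{F} and De Silva, Ferrari and Salsa~\cite{DFS}.

For $\I=-(-\Delta)^s$, problem~\eqref{eq} was introduced by Caffarelli, Roquejoffre and Sire~\cite{CRS}. Flat free boundaries are $C^{1,\alpha}$ by the work of De Silva and Roquejoffre~\cite{DR} for $s=1/2$, and of De Silva, Savin and Sire~\cite{DSS} for all $s$. For $s=1/2$, De Silva and Savin~\cite{DS} proved the regularity of Lipschitz free boundaries by means of a Weiss monotonicity formula. All these papers work with a local problem in one more dimension. Ros-Oton and Weidner~\cite{RW1,RW2} dispensed with this extension, and obtained the optimal regularity of minimizers and the flatness theorem for linear stable operators. Higher regularity for such operators is studied in~\cite{BRW}, and other variational problems in~\cite{ST,CM}.

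To our knowledge, the regularity of the free boundary has remained open for fully nonlinear nonlocal operators, even for the extremal ones. Here there is no extension, no energy and no integration by parts. In addition, solutions are not known to be classical in $\{u>0\}$, and a change of variables is not a small perturbation of a measurable kernel.

\medskip

We now give our assumptions. Fix $0<\gamma\le\Gamma$, and let $\mathcal L$ be the class of operators
\begin{equation}\label{lineal}
Lu(x)=\mathrm{P.V.}\int_{\R^N}[u(x+y)-u(x)]\frac{a(y/|y|)}{|y|^{N+2s}}\,dy,
\end{equation}
where $a:S^{N-1}\to[\gamma,\Gamma]$ is even and measurable. We consider
\begin{equation}\label{opp}
\I u=\inf_{i}\sup_{j}L_{ij}u,\qquad L_{ij}\in\mathcal L,
\end{equation}
with arbitrary index sets. Homogeneous kernels are natural for~\eqref{eq}, since without homogeneity solutions need not be comparable to $d^s$, see~\cite{RS}. We assume that $A\in C^1(S^{N-1})$ is positive, and we put
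$$
H(p)=|p|\,A(p/|p|)^{-1/s}.
$$
The functions $(p\cdot x)_+^s$ with $H(p)=1$ solve~\eqref{eq}, and we call them \emph{half-space solutions}. We write $\Ss(\Oo,C_0)$ for the set of viscosity solutions in an open set $\Oo$, with the equation relaxed to $|\I u|\le C_0$; see Definition~\ref{defsol}. A constant is \emph{universal} if it depends only on $N,s,\gamma,\Gamma$ and $A$.

Our first result deals with flat free boundaries.

\begin{teo}\label{teo1}
There are universal constants $\alpha,\epsilon_0\in(0,1)$ and $C>0$ with the following property. Let $u\in\Ss(B_1,1)$ and suppose that, for some $p$ with $H(p)=1$,
\begin{equation}\label{flat}
(p\cdot x-\epsilon_0)_+^s\le u(x)\le(p\cdot x+\epsilon_0)_+^s\quad\mbox{in } B_1.
\end{equation}
Then, in $B_{1/2}$, the set $\{u>0\}$ is the epigraph in the direction $p$ of a function with $C^{1,\alpha}$ norm at most $C$. Moreover, at each free boundary point $z\in B_{1/2}$ the vector $p_z=A(\nu(z))^{1/s}\nu(z)$ satisfies, for all $x\in B_1$,
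\begin{equation}\label{expansion}
\big(p_z\cdot(x-z)-C|x-z|^{1+\alpha}\big)_+^s\le u(x)\le\big(p_z\cdot(x-z)+C|x-z|^{1+\alpha}\big)_+^s.
\end{equation}
\end{teo}

The proof follows the compactness scheme of De Silva~\cite{D}. As in the linear case~\cite{RW2,RW3}, the linearization is a \emph{large} solution $v(x)x_N^{s-1}$ in a half-space, with a local oblique condition on $v$. Large solutions were studied in~\cite{Ab,G} for linear operators, and by D\'avila, Quaas and Topp~\cite{DQT} for the operators~\eqref{opp} with Dirichlet data. In our case the limit equation is still nonlinear, and the main point is that the oblique condition is inherited by tangential differences. We do not need a Harnack inequality for flat solutions, because the H\"older estimate for the limit problem applies directly to half-relaxed limits.

\medskip

The second result requires no smallness.

\begin{teo}\label{teo2}
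Let $u\in\Ss(B_1,C_0)$, and assume that $\{u>0\}$ coincides in $B_1$ with the epigraph of a Lipschitz function. Then the free boundary is locally $C^{1,\alpha}$, and~\eqref{expansion} holds near each of its points $z$, with $C$ depending on $u$ and $z$.

If $u\in\Ss(\R^N,0)$ and $\{u>0\}$ is the epigraph of a globally Lipschitz function, then $u$ is a translate of a half-space solution.
\end{teo}

We do not know in advance that blow-ups are homogeneous. Instead, we rescale around points where a slope of the free boundary is almost maximal, and reduce the dimension by a strong maximum principle for that slope. This principle must be proved on a surface which is only $C^{1,\alpha}$, where the free boundary condition cannot be differentiated. We compare two translates of the solution whose free boundaries cross, and we control the error due to the crossing with a singular barrier.

\medskip

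The third result solves the exterior Bernoulli problem. For the half Laplacian, this problem is studied in~\cite{JKS1,JKS2}.

\begin{teo}\label{teo3}
Let $E\subset\R^N$ be compact and star-shaped with respect to every point of a ball $B_{r_0}\subset E$. Then there is a continuous, compactly supported $u:\R^N\to[0,1]$ such that $u=1$ on $E$, $u\in\Ss(\R^N\setminus E,0)$, and $\{u>0\}$ is a star-shaped $C^{1,\alpha}$ domain. The condition $u/d^s=A(\nu)$ holds pointwise on its boundary. No other continuous, compactly supported solution with values in $[0,1]$ and equal to $1$ on $E$ has a Lipschitz positivity set.
\end{teo}

Section~\ref{secbasic} contains the definitions and the known results that we use. In Section~\ref{sechopf} we prove a Hopf type lemma, and in Section~\ref{secbar} we construct the barriers. Section~\ref{seclin} gives a Liouville theorem for the linearized problem. Theorems~\ref{teo1}, \ref{teo2} and~\ref{teo3} are proved in Sections~\ref{sec1}, \ref{sec2} and~\ref{sec3}.

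\section{Basic notation and notion of solution.}\label{secbasic}

We write $x=(x',x_N)$, $\R^N_+=\{x_N>0\}$ and $B_r^+=B_r\cap\R^N_+$. For every real $\tau$, the power $t_+^\tau$ is understood to be zero when $t\le0$. We put $t_-=(-t)_+$ and
$$
\omega(y)=(1+|y|)^{-N-2s},\qquad\|u\|_\omega=\int_{\R^N}|u|\,\omega,
$$
and $L^1_\omega$ is the corresponding space. The extremal operators are $\M^+=\sup_{L\in\mathcal L}L$ and $\M^-=\inf_{L\in\mathcal L}L$. The letter $L$ always denotes an arbitrary element of $\mathcal L$. A rotation of coordinates preserves our assumptions and the universal constants.

Inequalities are understood in the viscosity sense of~\cite{CS1}. Thus a function $u\in L^1_\omega\cap C(\Oo)$ satisfies $\I u\le C_0$ in $\Oo$ if, whenever $\varphi\in C^2$ touches $u$ from below at $x$ in a ball $B_\delta(x)\Subset\Oo$, the function $\tilde\varphi$ equal to $\varphi$ in the ball and to $u$ elsewhere satisfies $\I\tilde\varphi(x)\le C_0$. Letting $\delta\to0$ gives the following inequality. If $\M^-u\le C_0$ near $x$, and $T\in L^1_\omega$ is $C^2$ near $x$ and touches $u$ locally from below at $x$, then
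\begin{equation}\label{touch}
\M^-T(x)+\int_{\R^N}\frac{\gamma(u-T)_+(y)-\Gamma(u-T)_-(y)}{|x-y|^{N+2s}}\,dy\le C_0.
\end{equation}

\begin{defi}\label{defsol}
Let $u\in C(\Oo)\cap L^1_\omega$ be nonnegative in $\R^N$. Put $\Omega_u=\{u>0\}\cap\Oo$ and $F(u)=\partial\Omega_u\cap\Oo$. We say that $u\in\Ss(\Oo,C_0)$ if $-C_0\le\I u\le C_0$ in $\Omega_u$ and, for all $z\in F(u)$ and $\phi\in C^2$ with $\phi(z)=0$ and $D\phi(z)\ne0$,
\begin{align}
\phi_+^s\le u\ \mbox{ near } z\quad&\Longrightarrow\quad H(D\phi(z))\le1,\label{super}\\
\phi_+^s\ge u\ \mbox{ near } z\quad&\Longrightarrow\quad H(D\phi(z))\ge1.\label{sub}
\end{align}
\end{defi}

A zero of $u$ is a global minimum, so $\I u\ge-C_0$ in all of $\Oo$. The rescaled function
$$
u_{z,r}(x)=r^{-s}u(z+rx)
$$
belongs to $\Ss(r^{-1}(\Oo-z),r^sC_0)$.

We use four known results. In them, all functions are in $L^1_\omega$ and are continuous in the open set where an inequality is imposed. The constants $C$ and $\bar\alpha\in(0,s)$ are universal.
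\begin{itemize}
\item[(K1)] If $\I u\le C_1$ and $\I v\ge-C_2$ in $\Oo$, then $\M^-(u-v)\le C_1+C_2$ in $\Oo$. Viscosity inequalities are preserved under convergence that is locally uniform in $\Oo$ and holds in $L^1_\omega$. The Dirichlet problem for $\I u=0$ in a ball, with bounded continuous exterior data, has a solution in $C(\R^N)$. See~\cite{CS1,CS2,BCI} and~\cite[Chapter 3]{FR}.

\item[(K2)] If $\M^+u\ge-C_0$ in $B_1$, then $\sup_{B_{1/2}}u\le C(\|u\|_\omega+C_0)$. If also $\M^-u\le C_0$ in $B_1$, the same bound holds for $\|u\|_{C^{\bar\alpha}(B_{1/2})}$. See~\cite{CS1,CS3}.

\item[(K3)] Let $u\in C(\R^N)$ vanish in $\{x_N\le0\}$ and satisfy $\M^-u\le0\le\M^+u$ in $\R^N_+$. If $|u|\le C(1+|x|)^{s+\sigma}$ with $0\le\sigma<\bar\alpha$, then $u$ is a multiple of $(x_N)_+^s$. This follows by rescaling the $C^{\bar\alpha}$ estimate for $u/x_N^s$ of~\cite[Proposition 1.1]{RS}, which gives $[u/x_N^s]_{C^{\bar\alpha}(B_R^+)}\le CR^{\sigma-\bar\alpha}$ for $R\ge1$.

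\item[(K4)] If $\M^+u\ge-C_0$ in $B_3$ and $u=0$ in $B_1$, then $u\le C(\|u\|_\omega+C_0)(|x|-1)_+^s$ in $B_2$. This follows from (K2) and the radial supersolution of~\cite[Section 3]{RS}.
\end{itemize}

\section{A Hopf type comparison principle}\label{sechopf}

The next lemma is a version of Silvestre's growth argument~\cite{S}, stated so that it applies to unbounded functions.

\begin{lema}\label{hopf}
Let $\Oo\subset B_{1/2}$ be open. Let $\Phi:\R^N\to[0,1]$ be continuous, zero outside $\Oo$ and $C^2$ in $\Oo$, with $\M^-\Phi\ge-C_1$ in $\Oo$. There is $c>0$, depending only on $C_1$ and universal constants, such that the following holds. Let $Y\in L^1_\omega\cap C(\Oo)$ be lower semicontinuous in $B_1$, let $C_0\ge0$, and assume
$$
\M^-Y\le C_0\ \mbox{ in }\Oo,\qquad Y\ge0\ \mbox{ in } B_1\setminus\Oo,\qquad C_0+\|Y_-\|_\omega\le c\|Y_+\|_\omega.
$$
Then $Y\ge c\|Y_+\|_\omega\Phi$ in $B_1$.
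\end{lema}

\begin{proof}
We may assume that $m=\|Y_+\|_\omega>0$. If the conclusion fails, $Y-cm\Phi$ has a negative minimum $\mu$ over $B_1$, attained at some $x\in\Oo$. We use~\eqref{touch} with $T=cm\Phi+\mu$. We have $Y-T\ge Y-cm$ everywhere, and $(Y-T)_-=0$ in $B_1$. Also, $|x-y|^{-N-2s}$ is at least $\omega(y)$ for all $y$, and at most $C\omega(y)$ for $|y|\ge1$. Hence
$$
C_0\ge-C_1cm+\gamma m-Ccm-C\|Y_-\|_\omega,
$$
which is false when $c$ is small.
\end{proof}

One admissible choice is $\Oo=B_{1/2}$ and $\Phi=(1-4|x|^2)_+^s$. Indeed, $L\Phi$ is a negative constant in $B_{1/2}$, bounded independently of $L$, as one sees by integrating the classical one-dimensional formula over the lines through $x$. Other choices are given below.

\section{Barriers}\label{secbar}

For $-1<\tau<2s$, polar coordinates give $L(x_N)_+^\tau=\kappa_L\,c(\tau)\,x_N^{\tau-2s}$ in $\R^N_+$. Here $\kappa_L$ lies between two positive universal constants, and
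$$
c(\tau)=\mathrm{P.V.}\int_\R\frac{(1+t)_+^\tau-1}{|t|^{1+2s}}\,dt.
$$
This function is strictly convex and vanishes at $s-1$ and $s$, see~\cite{RS,RW3}. So it is negative in $(s-1,s)$ and positive in $(s,2s)$.

We often use the elementary inequality
\begin{equation}\label{elem}
|t_+^s-r_+^s|\le|t-r|\,|r|^{s-1},\qquad t\in\R,\ r\ne0.
\end{equation}
If $P$ is affine, it allows us to differentiate $L(x_N+\epsilon P)_+^s=0$ at $\epsilon=0$, and we get
\begin{equation}\label{affine}
L\big(P\,(x_N)_+^{s-1}\big)=0\quad\mbox{in }\R^N_+.
\end{equation}

Let $0<\ell\le1/2$. We call a Lipschitz function $\rho:\R^N\to\R$ \emph{$\ell$-flat at $x$} if $|D\rho-e_N|\le\ell$ a.e.\ in $\R^N$, $r:=\rho(x)>0$, and $\rho$ is $C^2$ in $B_{r/4}(x)$ with $r|D^2\rho|\le\ell$ there. Integration on vertical lines then gives
\begin{equation}\label{integ}
\int_{B_R(x)}|\rho|^\tau\le C_\tau R^{N+\tau}\qquad\mbox{for } R\ge r/4,\ \tau>-1.
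\end{equation}

Part (ii) of the next lemma is a variant, for Lipschitz domains, of the product estimate in~\cite[Lemma 4.1]{DQT}.

\begin{lema}\label{lemapower}
Let $-1<\tau<2s$, let $\rho$ be $\ell$-flat at $x$, and put $r=\rho(x)$. The following statements hold with positive constants independent of $\rho$, $x$ and $L$.
\begin{itemize}
\item[(i)] If $\ell$ is small in terms of $\tau$, then $L\rho_+^\tau(x)\le-cr^{\tau-2s}$ for $s-1<\tau<s$, and $L\rho_+^\tau(x)\ge cr^{\tau-2s}$ for $s<\tau<2s$.
\item[(ii)] If $\xi=|\cdot-z|^\kappa$ with $\rho(z)=0$, $0<\kappa\le1$ and $\kappa+\tau<2s$, then
$$
|L(\xi\rho_+^\tau)(x)-\xi(x)L\rho_+^\tau(x)|\le Cr^{\kappa+\tau-2s}.
$$
\item[(iii)] If $\xi\in C_c^\infty(\R^N)$, $\tau\ge s$ and $r\le1$, the same difference is bounded by a constant $C_\xi$.
\end{itemize}
\end{lema}

\begin{proof}
(i) By translation and scaling we may take $x=e_N$ and $r=1$. Then $|\rho(y)-y_N|\le\ell|y-e_N|$. Along any sequence with $\ell\to0$, we have $\rho_+^\tau\to(y_N)_+^\tau$ in $C^2(B_{1/4}(e_N))$ and almost everywhere. The convergence also holds in $L^1_\omega$, since~\eqref{integ} controls the tails and, used with a slightly smaller exponent when $\tau<0$, gives uniform integrability. Hence $L\rho_+^\tau(x)-\kappa_Lc(\tau)\to0$ uniformly in $L$.

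(ii) The difference is $Lf(x)$, where $f=(\xi-\xi(x))\rho_+^\tau$. In $B_{r/4}(x)$ we have $|y-z|\ge r/3$, and so $|D^2f|\le Cr^{\kappa+\tau-2}$. Outside this ball, $|f(y)|\le|y-x|^\kappa\rho_+^\tau(y)$, and we sum~\eqref{integ} over dyadic annuli. Both regions contribute at most $Cr^{\kappa+\tau-2s}$.

(iii) Now $|D^2f|\le Cr^{\tau-1}$ in $B_{r/4}(x)$, and $|f(y)|\le C\min\{|y-x|,1\}\rho_+^\tau(y)$ outside. The same computation applies, because $\tau<2s<\tau+1$.
\end{proof}

Fix $\chi\in C_c^\infty(B_{1/2})$ with $0\le\chi\le1$ and $\chi=1$ in $B_{1/4}$. By (i) and (iii), we may use Lemma~\ref{hopf} with
\begin{equation}\label{Phi}
\Phi=\chi\rho_+^\tau,\qquad\Oo=\{\rho>0\}\cap B_{1/2}
\end{equation}
in two cases. The first is $\rho=x_N$ and $\tau=s$. In the second, $s<\tau<2s$, $\rho(0)=0$, and $\rho$ is $\ell$-flat at every point where it is positive, with $\ell$ small.

For $\eta\in C^2(\R^N)$ we put $[\eta]=\|D\eta\|_\infty+\|D^2\eta\|_\infty$. The next proof compares with a tangent plane, as in~\cite{RS2}.

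\begin{lema}\label{lemacrit}
There are universal $\ell_0,c,C>0$ such that:
\begin{itemize}
\item[(i)] $|L(\eta\,(x_N)_+^{s-1})|\le C[\eta]\,x_N^{-s/4}$ for $0<x_N\le2$.
\item[(ii)] If $\phi=x_N+\eta$ with $\|D\eta\|_\infty\le\ell_0$, and if $0<\phi(x)\le1$ and $\phi(x)[\eta]\le\ell_0$, then
$$
|L\phi_+^s(x)|\le C[\eta]\,\phi(x)^{-s/4},\qquad L\phi_+^{3s/2}(x)\ge c\,\phi(x)^{-s/2}.
$$
\end{itemize}
\end{lema}

\begin{proof}
Let $P$ be the affine function tangent to $\eta$ at $x$. Then
$$
|\eta-P|(y)\le2[\eta]\min\{|y-x|^2,|y-x|\}\le2[\eta]\,|y-x|^{1+3s/4}.
$$
For (i), put $l=y_N$ and $f=(\eta-P)l_+^{s-1}$. For (ii), put $l=y_N+P$ and $f=\phi_+^s-l_+^s$. By~\eqref{affine}, and because $Ll_+^s(x)=0$, we have to estimate $Lf(x)$ in both cases. By~\eqref{elem}, $|f|\le|\eta-P|\,|l|^{s-1}$. With $r=l(x)$, the ball $B_{r/4}(x)$ contributes at most $C[\eta]r^{1-s}$. By~\eqref{integ}, its complement contributes at most $C[\eta]r^{-s/4}$. The last inequality in (ii) is Lemma~\ref{lemapower}(i).
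\end{proof}

Suppose that $\phi$ is $C^2$ near $z$ and $D\phi(z)\ne0$. We may cut off the difference between $\phi$ and its tangent plane outside a small ball centered at $z$. After a rotation, Lemma~\ref{lemacrit}(ii) then applies to a multiple of $\phi$. For the modified function,
\begin{equation}\label{strict}
\M^-\big(\phi_+^s+\phi_+^{3s/2}\big)(x)\to+\infty,\qquad\M^+\big(\phi_+^s-\phi_+^{3s/2}\big)(x)\to-\infty
\end{equation}
as $\phi(x)\to0^+$. This is uniform in $x$, and under the addition of constants to $\phi$.

\section{The linearized problem}\label{seclin}

For a function $v$ on $\R^N_+$, let $\hat v=v\,x_N^{s-1}$ in $\R^N_+$ and $\hat v=0$ elsewhere. We fix a vector $b$ with $b_N=1$ and $|b|\le b_0$, where $b_0=\sup|DH|\cdot\max\{|p|:H(p)=1\}$ is universal.

\begin{defi}
A function $v\in C(\R^N_+)$ belongs to $\Nn(b)$ if $\M^-\hat v\le0\le\M^+\hat v$ in $\R^N_+$, and $v$ has a lower semicontinuous extension $\underline v$ and an upper semicontinuous extension $\overline v$ to $\overline{\R^N_+}$ with the following properties.
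\begin{itemize}
\item[(i)] $|\underline v|,|\overline v|\le C(1+|x|)^{1+s/2}$ for some $C$.
\item[(ii)] If $\eta\in C^2$ touches $\underline v$ from below (resp.\ $\overline v$ from above) at $z\in\partial\R^N_+$, then $b\cdot D\eta(z)\le0$ (resp.\ $\ge0$).
\end{itemize}
\end{defi}

The class is invariant under dilations, tangential translations, multiplication by real numbers and addition of constants. Suppose that
$$
\psi=P+\eta+Mx_N^{1+s/2},\qquad P\mbox{ affine},\quad M\ge0,
$$
touches $v$ locally from below at a point $x$ with $0<x_N\le2$. Then~\eqref{touch}, \eqref{affine} and Lemma~\ref{lemacrit}(i) give
\begin{equation}\label{star}
cMx_N^{-s/2}-C[\eta]x_N^{-s/4}+\int_{\R^N_+}\frac{\gamma(v-\psi)_+-\Gamma(v-\psi)_-}{|x-y|^{N+2s}}\,y_N^{s-1}dy\le0.
\end{equation}
This uses only the inequality $\M^-\hat v\le0$.

\begin{lema}\label{holder}
There are universal $\beta\in(0,\bar\alpha/2)$ and $C$ such that, if $v\in\Nn(b)$ and $|\underline v|,|\overline v|\le(1+|x|)^{1+s/2}$, then $\underline v=\overline v$ and $\|v\|_{C^\beta(B_2^+)}\le C$.
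\end{lema}

\begin{proof}
\emph{Step 1.} We claim that there are universal $\theta,r\in(0,1/2)$ with this property: if $v\in\Nn(b)$, $\underline v\ge0$ in $\overline{B_1^+}$, $v\ge1$ on half of the measure of $B_1^+$, and $\|\hat v_-\|_\omega\le\theta$, then $\underline v\ge\theta$ in $\overline{B_r^+}$.

Take $\eta\in C_c^\infty(\R^N)$ equal to $1+\sin(32b_0x_N)-16|x|^2$ in $\overline B_1$, and put $\psi_0=\eta+x_N^{1+s/2}$. Then $\psi_0(0)=1$, $\psi_0\le3$ in $\overline{B_1^+}$, and $\psi_0<0$ in $\overline{B_1^+}\setminus B_{1/2}$. Also $b\cdot D\eta>0$ on $B_1\cap\partial\R^N_+$.

Let $\delta>0$ be small, and suppose that $\underline v-\delta\psi_0$ has a negative minimum $\mu$ over $\overline{B_1^+}$. It is attained at some $x$ with $|x|<1/2$, and the boundary condition forces $x_N>0$. We use~\eqref{star} with $\psi=\delta\psi_0+\mu$. The sum of its first two terms is at least $-C\delta$. In $B_1^+$ we have $v-\psi\ge0$, and $v-\psi\ge1/2$ on half of this set. Outside $B_1$ we have $(v-\psi)_-\le v_-+\delta|\psi_0|$. Thus $c\le C\delta+C\theta$, which is false for small $\delta$ and $\theta=\delta/2$. So $\underline v\ge\delta\psi_0$, and the claim follows.

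\emph{Step 2.} Fix $z\in\partial\R^N_+$ with $|z|\le2$, and a small $\sigma>0$. For a universal $C$, the extensions of $V(x)=v(z+\sigma x)/C$ are bounded by $\max\{1,\sigma|x|\}^{1+s/2}$. We construct nested intervals $[m_k,M_k]$ of length $2r^{\beta k}$ that contain the values of $\underline V$ and $\overline V$ on $\overline{B^+_{r^k}}$. We start with $[m_0,M_0]=[-1,1]$.

Given the intervals up to index $k$, consider the two functions
$$
r^{-\beta k}\big(V(r^kx)-m_k\big),\qquad r^{-\beta k}\big(M_k-V(r^kx)\big).
$$
They are nonnegative in the closed unit half-ball, and their sum is $2$. By the previous intervals and the growth bound, their negative parts are at most
$$
2\big((|x|/r)^\beta-1\big)+2(\sigma|x|)^{1+s/2}\qquad\mbox{for }|x|\ge1.
$$
If $\beta$ and $\sigma$ are small, Step 1 applies to one of the two functions. If moreover $2(1-r^\beta)\le\theta$, this produces the next interval. It follows that $\underline v(z)=\overline v(z)$, and that
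\begin{equation}\label{bdryosc}
|v(y)-v(z)|\le C\big(|y-z|^\beta+|y-z|^{1+s/2}\big)\quad\mbox{in }\R^N_+.
\end{equation}
By scaling, $\underline v=\overline v$ on the whole boundary.

Finally, let $x\in B_2^+$, $z=(x',0)$ and $t=x_N$. By~\eqref{bdryosc}, the function $W(y)=t^{-\beta}(v(z+ty)-v(z))$ satisfies $\|\hat W\|_\omega\le C$. Then (K2) in $B_1(e_N)$ gives $[v]_{C^\beta(B_{t/2}(x))}\le C$. Together with~\eqref{bdryosc}, this proves the estimate.
\end{proof}

From now on the elements of $\Nn(b)$ are continuous up to the boundary. Decreasing $\beta$, we assume that $1/\beta$ is not an integer, and we fix
$$
\alpha=\beta/2.
$$
The next two lemmas play the role of known results on second-order oblique problems~\cite{MS,LZ}. The first is modelled on the asymptotic developments in~\cite{C}.

\begin{lema}\label{lemaexp}
Let $v\in\Nn(b)$. Suppose that $v(\cdot,0)$ is touched from below at $0$ by a $C^2$ function with gradient $p'$. Then $v(0,t)\ge v(0)-Ct$ for small $t>0$, with $C$ depending on $v$ and the touching function. Moreover, there is $p=(p',p_N)$ with $b\cdot p\le0$ such that
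$$
\frac{v(rx)-v(0)}{r}\to p\cdot x\quad\mbox{in } L^1_{loc}(\R^N_+)\quad\mbox{as } r\to0.
$$
\end{lema}

\begin{proof}
Take $\eta\in C_c^\infty(\R^N)$ equal to $v(0)+p'\cdot x'-C_1|x|^2$ in $\overline B_2$. For large $C_1$, we have $\eta\le v$ on $\overline B_2\cap\partial\R^N_+$ and on $\overline{B_2^+}\setminus B_1$. Fix $M$ so large that the first two terms of~\eqref{star} have sum at least $1$ for $0<x_N\le2$. Put $\psi=\eta+Mx_N^{1+s/2}$, so that $\M^-\hat\psi\ge1$ in $B_2^+$.

We claim that $v\ge\psi-Qx_N$ in $B_2^+$ for some $Q\ge2M$. Otherwise, for each such $Q$, the function $v-\psi+Qx_N$ has a negative minimum over $\overline{B_2^+}$, attained in $B_1^+$. Then~\eqref{star} gives
$$
1\le C\int_{\R^N_+}(v-\psi+Qy_N)_-\,y_N^{s-1}\omega\,dy.
$$
The right-hand side tends to zero as $Q\to\infty$, by dominated convergence. This proves the claim and the first assertion.

Let $p_N=\liminf_{x\to0}(v-\psi)/x_N\ge-Q$. For every $a<p_N$, the function $\eta+ax_N$ touches $v$ from below at $0$, so $b\cdot(p',a)\le0$. Hence $p_N$ is finite and $b\cdot p\le0$.

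The function $Z=\hat v-\hat\psi-p_N(x_N)_+^s$ satisfies $\M^-Z\le0$ in $B_2^+$. Also, $Z\ge-\sigma(r)(x_N)_+^s$ in $B_r$ for $r\le1$, where $\sigma\ge0$ is bounded and $\sigma(r)\to0$ as $r\to0$. Put
$$
Y_r(x)=r^{-s}Z(rx)+\sigma(r)(x_N)_+^s.
$$
This function is nonnegative and lower semicontinuous in $B_1$. Its negative part tends to zero pointwise, and is at most $C(x_N)_+^s$ in $B_{1/r}$. The complement of $B_{1/r}$ contributes $O(r^s)$ to the norm of this negative part. Thus $\|(Y_r)_-\|_\omega\to0$.

Since $\liminf_{x\to0}Y_r/x_N^s=\sigma(r)$, Lemma~\ref{hopf} with $\Phi=\chi(x_N)_+^s$ yields
$$
c\|(Y_r)_+\|_\omega\le\max\{\|(Y_r)_-\|_\omega,\sigma(r)\}\to0.
$$
So $r^{-s}Z(r\,\cdot)\to0$ in $L^1_\omega$, which gives the stated limit.
\end{proof}

For $h\in\partial\R^N_+$ we write $v_h=v(\cdot+h)-v$. The translation invariance of the equation enters through the condition
\begin{equation}\label{diff}
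\M^-\hat v_h\le0\le\M^+\hat v_h\quad\mbox{in }\R^N_+,\quad\mbox{for all } h\in\partial\R^N_+.
\end{equation}

\begin{lema}\label{lemadiff}
If $v\in\Nn(b)$ satisfies~\eqref{diff}, then $v_h\in\Nn(b)$ for all $h\in\partial\R^N_+$.
\end{lema}

\begin{proof}
By symmetry and translation, it is enough to exclude that some $\eta\in C_c^2$ with $b\cdot D\eta(0)<0$ touches $v_h$ from above at $0$. Near $0$, we add $\sigma x_N+|x|^2$ to $\eta$, with $\sigma>0$ small. Then $v_h-\psi$, where $\psi=\eta-x_N^{1+s/2}$, has a strict maximum at $0$ over some $\overline{B_r^+}$. Let $(x_k,\zeta_k)$ maximize
$$
v(x+h)-v(x+\zeta)-\psi(x)-k|\zeta|^2,\qquad x\in\overline{B_r^+},\quad\zeta\in\overline B_1\cap\partial\R^N_+.
$$
Then $(x_k,\zeta_k)\to(0,0)$. If $t_k=(x_k)_N>0$, we apply~\eqref{star} to $v(\cdot+\zeta_k)-v(\cdot+h)$ and get $ct_k^{-s/2}\le Ct_k^{-s/4}+C$, with constants independent of $k$. Hence $t_k=0$ for large $k$.

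Varying $\zeta$, we see that the boundary values of $v$ are touched from below at $x_k+\zeta_k$, with gradient $q'=-2k\zeta_k'$. Varying $x$ with $x+\zeta$ fixed, we see that they are touched from above at $x_k+h$, with gradient $p'=q'+D_{x'}\eta(x_k)$. Lemma~\ref{lemaexp}, applied to $v$ and $-v$ at these points, gives expansions with vectors $q=(q',q_N)$ and $p=(p',p_N)$ such that $b\cdot q\le0\le b\cdot p$.

Now keep $\zeta=\zeta_k$ and blow up the maximum property at $x_k$. We obtain $(p-q)\cdot y\le D\eta(x_k)\cdot y$ for $y\in\R^N_+$, that is, $p_N-q_N\le\partial_N\eta(x_k)$. Therefore $b\cdot D\eta(x_k)\ge b\cdot(p-q)\ge0$. This is a contradiction for large $k$.
\end{proof}

\begin{prop}\label{liouville}
Let $v\in\Nn(b)$ satisfy~\eqref{diff} and $|v|\le C(1+|x|)^{1+\alpha}$. Then $v$ is affine and $b\cdot Dv=0$.
\end{prop}

\begin{proof}
We iterate incremental quotients as in~\cite[Section 5.3]{CC}. For $\mu\in[0,1]$, consider the estimate
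\begin{equation}\label{Pmu}
|v_h(x)|\le C|h|^\mu R^{1+\alpha-\mu}\qquad\mbox{for } R\ge1\mbox{ and }|x|,|h|\le R.
\end{equation}
It holds for $\mu=0$. If it holds for $\mu$, then Lemmas~\ref{lemadiff} and~\ref{holder}, applied to $v_h(R\,\cdot)$, give
\begin{equation}\label{Pmu2}
[v_h]_{C^\beta(B_{2R}^+)}\le C|h|^\mu R^{1+\alpha-\mu-\beta}.
\end{equation}
Since $v_{2h}(x)-2v_h(x)=v_h(x+h)-v_h(x)$, this difference is bounded by $C|h|^{\mu+\beta}R^{1+\alpha-\mu-\beta}$. Choosing $j$ with $R/2<2^j|h|\le R$, we find
$$
|v_h(x)|\le2^{-j}|v_{2^jh}(x)|+C\sum_{0\le i<j}2^{-i}(2^i|h|)^{\mu+\beta}R^{1+\alpha-\mu-\beta}.
$$
If $\mu+\beta\ne1$, this is~\eqref{Pmu} with exponent $\min\{\mu+\beta,1\}$. We reach $\mu=1$ in finitely many steps. Letting $R\to\infty$ in~\eqref{Pmu2}, we conclude that every $v_h$ is constant.

Thus $v=q'\cdot x'+f(x_N)$. By Lemma~\ref{lemaexp} for $\pm v$, we have $|f(t)-f(0)|\le Ct$ for small $t$. In view of~\eqref{affine}, (K3) applies to $(f(x_N)-f(0))(x_N)_+^{s-1}$. So $f$ is affine, and the boundary condition gives $b\cdot Dv=0$.
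\end{proof}

\section{Proof of Theorem~\ref{teo1}.}\label{sec1}

For $z\in F(u)$, let $\fl(u,z,r)$ be the least $h\ge0$ for which some $p$ with $H(p)=1$ satisfies
$$
(p\cdot(x-z)-h)_+\le u(x)^{1/s}\le(p\cdot(x-z)+h)_+\quad\mbox{in } B_r(z).
$$
If $(p,h)$ and $(\tilde p,\tilde h)$ both satisfy these inequalities, then evaluating at $z\pm y$ gives
\begin{equation}\label{slopes}
r|p-\tilde p|\le2(h+\tilde h).
\end{equation}
As for nonlocal minimal surfaces~\cite{CRSa}, we improve the flatness at one scale by assuming it at all larger scales.

\begin{prop}\label{improve}
There is a universal $\delta_0>0$ with the following property. Let $0<\epsilon\le\delta_0$, $u\in\Ss(B_{1/\delta_0},\delta_0\epsilon)$ and $0\in F(u)$. If
$$
\fl(u,0,2^j)\le\epsilon\,2^{j(1+\alpha)}
$$
for all integers $j\ge0$, then the same holds for $j=-1$.
\end{prop}

\begin{proof}
Suppose that there are counterexamples $u_k$, for operators $\I_k$, with $\epsilon_k\le\delta_k\to0$. We write $w_k=u_k^{1/s}$ and $\Omega_k=\Omega_{u_k}$.

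After a rotation and a multiplication of $u_k$ by a constant comparable to $1$, the vector $p$ for $j=0$ is $e_N$. This changes $H$ into a function $H_k$ with $H_k(e_N)=1$. The gradients $DH_k$ are equicontinuous near $e_N$, and we may assume that $DH_k(e_N)\to b$. Then $|b|\le b_0$, and $b_N=1$ by homogeneity.

\emph{Step 1: the limit.} Put $m(x)=(1+|x|)^{1+\alpha}$. Summing~\eqref{slopes} over dyadic scales, we get
\begin{equation}\label{global}
(x_N-C\epsilon_km)_+\le w_k\le(x_N+C\epsilon_km)_+\quad\mbox{in }\R^N.
\end{equation}
By~\eqref{elem}, the functions $W_k=(u_k-(x_N)_+^s)/(s\epsilon_k)$ are bounded by $Cm|x_N|^{s-1}\in L^1_\omega$. On any compact subset of $\{x_N<0\}$ they vanish for large $k$. On any compact subset of $\R^N_+$ they satisfy $|\I_kW_k|\le C\delta_k$ for large $k$, because $L(x_N)_+^s=0$ for every $L$.

By (K2), a subsequence converges locally uniformly in $\R^N_+$, and in $L^1_\omega$, to a function $\hat v$ with $|v|\le Cm$. By (K1), $\M^-\hat v\le0\le\M^+\hat v$ and~\eqref{diff} holds. The functions $v_k=(w_k-x_N)/\epsilon_k$ converge to $v$ locally uniformly in $\R^N_+$. We introduce the half-relaxed limits~\cite{BP}
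$$
\underline v(x)=\liminf_{k\to\infty,\ y\to x}v_k(y),\qquad\overline v(x)=\limsup_{k\to\infty,\ \overline\Omega_k\ni y\to x}v_k(y).
$$
By~\eqref{global}, on $\overline{\R^N_+}$ these are semicontinuous extensions of $v$, bounded by $Cm$. Moreover, $\underline v=+\infty$ in $\{x_N<0\}$, and points of $\overline\Omega_k$ can accumulate only in $\overline{\R^N_+}$.

\emph{Step 2: the boundary condition.} Suppose that $\eta\in C_c^2$ touches $\underline v$ from below at $z\in\partial\R^N_+$, and that $b\cdot D\eta(z)>0$. Near $z$, we subtract $\sigma x_N+|x-z|^2$ from $\eta$, with $\sigma>0$ small. Then $\underline v-\eta-s^{-1}(x_N)_+^{1+s/2}$ has a strict zero minimum at $z$ over some ball $\overline B_r(z)$.

Let $G_k$ be the inverse of $t\mapsto t^s+\epsilon_kt^{3s/2}$ on $[0,\infty)$. Uniformly in that ball,
$$
\frac{G_k(u_k)-x_N}{\epsilon_k}-\eta=v_k-\eta-\frac1s(x_N)_+^{1+s/2}+o(1).
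$$
So the minimum $c_k$ of the left-hand side tends to $0$, and it is attained at points $x_k\to z$. Put
$$
\phi_k=x_N+\epsilon_k(\eta+c_k),\qquad T_k=(\phi_k)_+^s+\epsilon_k(\phi_k)_+^{3s/2}.
$$
Then $T_k\le u_k$ in $B_r(z)$, with equality at $x_k$, and $\|u_k-T_k\|_\omega\le C\epsilon_k$. Also $t_k:=\phi_k(x_k)=G_k(u_k(x_k))\ge0$, and $t_k\to0$. If $t_k>0$, then~\eqref{touch} and Lemma~\ref{lemacrit}(ii) give
$$
\epsilon_k\big(ct_k^{-s/2}-Ct_k^{-s/4}-C\big)\le C\delta_k\epsilon_k,
$$
which is false for large $k$. Thus $t_k=0$ and $x_k\in F(u_k)$. By~\eqref{super}, $H_k(e_N+\epsilon_kD\eta(x_k))\le1$. In the limit, $b\cdot D\eta(z)\le0$, a contradiction.

For $\overline v$ we reverse the signs. We let $G_k$ be the inverse of $t^s-\epsilon_kt^{3s/2}$ on a fixed bounded interval, and we maximize over $\overline\Omega_k\cap\overline B_r(z)$. Then $(\phi_k)_+^s-\epsilon_k(\phi_k)_+^{3s/2}$ touches $u_k$ from above at a point of $\overline\Omega_k$. As before, this point lies on $F(u_k)$, and we use~\eqref{sub}. Hence $v\in\Nn(b)$.

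\emph{Step 3: conclusion.} By Lemma~\ref{holder}, $\underline v=\overline v$. Since $0\in F(u_k)$, we have $v(0)=0$. By Proposition~\ref{liouville}, $v=q\cdot x$ with $b\cdot q=0$. It follows that $v_k\ge q\cdot x-o(1)$ in $B_{1/2}$, and $v_k\le q\cdot x+o(1)$ in $\overline\Omega_k\cap B_{1/2}$. That is,
$$
\big((e_N+\epsilon_kq)\cdot x-o(\epsilon_k)\big)_+\le w_k\le\big((e_N+\epsilon_kq)\cdot x+o(\epsilon_k)\big)_+\quad\mbox{in } B_{1/2}.
$$
Finally, $H_k(e_N+\epsilon_kq)=1+o(\epsilon_k)$. Dividing the slope by this number, we obtain $\fl(u_k,0,1/2)=o(\epsilon_k)$. This contradicts the choice of $u_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo1}:]
By~\eqref{flat}, $u$ is positive and bounded in the ball of radius $1/4$ centered at $p/(2|p|)$. Lemma~\ref{hopf}, rescaled to this ball, shows that $\|u\|_\omega\le C$. We replace $u$ by $(p\cdot x)_+^s$ outside $B_1$. Now~\eqref{flat} holds in $\R^N$, and $u\in\Ss(B_{7/8},C_1)$ with $C_1$ universal.

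Fix a small universal $\epsilon\le\delta_0$. Choose $r\le\delta_0/8$ with $C_1r^s\le\delta_0\epsilon$, and put $\epsilon_0=\epsilon r/2$. If $z\in F(u)\cap B_{3/4}$, then $|p\cdot z|\le\epsilon_0$, and so $\fl(u,z,R)\le\epsilon r$ for every $R$. Since $\alpha<s$, we can apply Proposition~\ref{improve} successively to $u_{z,2^{-i}r}$, with $\epsilon2^{-i\alpha}$ in place of $\epsilon$. We get
$$
\fl(u,z,2^{-i}r)\le\epsilon r\,2^{-i(1+\alpha)}\quad\mbox{for all } i\ge0.
$$
By~\eqref{slopes}, the corresponding slopes converge to a vector $p_z$ with $H(p_z)=1$ and $|p_z-p|\le C\epsilon$. Moreover, \eqref{expansion} holds with the constant $C\epsilon r^{-\alpha}$.

Let $y,z\in F(u)\cap B_{3/4}$. Then $|p\cdot(y-z)|\le C\epsilon|y-z|$. This follows from~\eqref{expansion} if $|y-z|\le r$, and from~\eqref{flat} otherwise. Together with~\eqref{flat}, it shows that $\{u>0\}$ is a Lipschitz epigraph in the direction $p$ in $B_{5/8}$. By~\eqref{expansion}, the graph is differentiable at $z$, with normal $p_z/|p_z|$. Comparing the expansions at $y$ and $z$ in $B_{|y-z|}(z)$, and using~\eqref{slopes}, we obtain $|p_y-p_z|\le C|y-z|^\alpha$.
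\end{proof}

\section{Proof of Theorem~\ref{teo2}.}\label{sec2}

In this section we fix $\I$ and a Lipschitz constant $\Lambda$, on which constants may depend. Let $\Ff$ be the set of all $U\in\Ss(\R^N,0)$ such that $\Omega_U=\{x_N>g_U(x')\}$, where $g_U(0)=0$ and $g_U$ is $\Lambda$-Lipschitz.

\begin{lema}\label{growth}
There are $c,C>0$ with the following property. Let $u\in\Ss(\Oo,C_0)$, $x\in\Omega_u$ and $r=\dist(x,F(u))$. Suppose that $r^sC_0\le c$, that $B_{r/c}(x)\subset\Oo$, and that $\Omega_u$ is a $\Lambda$-Lipschitz epigraph in this ball. Then $cr^s\le u(x)\le Cr^s$.
\end{lema}

\begin{proof}
We rescale so that $x=0$ and $r=1/2$; then $C_0$ is small. Put $m=\|u\|_\omega$. By Lemma~\ref{hopf}, either $m\le CC_0$ or
\begin{equation}\label{ball}
u(y)\ge c_1m(1-4|y|^2)_+^s,
\end{equation}
with $c_1$ universal. In the second case, \eqref{super} at a free boundary point on $\partial B_{1/2}$ gives $m\le C$. In both cases, (K2) gives $u(0)\le C$.

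The Lipschitz assumption provides a unit ball $B\subset\{u=0\}$ that touches $F(u)$ and lies at a bounded distance from $0$. By (K4), $u\le C(m+C_0)\dist(\cdot,B)^s$ near $B$. Then~\eqref{sub} bounds $m+C_0$ from below. Since $C_0$ is small, $m$ is bounded from below, and~\eqref{ball} holds. This gives the lower bound.
\end{proof}

\begin{lema}\label{compact}
Let $u_k\in\Ff$. Alternatively, let $u_k=u_{z,r_k}$ with $r_k\to0$, where $u\in\Ss(B_1,C_0)$, $z\in F(u)$, and $\Omega_u$ is a $\Lambda$-Lipschitz epigraph in the direction $e_N$. Then a subsequence converges to some $U\in\Ff$, locally uniformly and in $L^1_\omega$, and the graphs converge locally uniformly. If $U$ is a half-space solution, then $\fl(u_k,0,R)\to0$ for every $R$.
\end{lema}

\begin{proof}
The graphs are compact by the Arzel\`a--Ascoli theorem, and the functions are compact by Lemma~\ref{growth} and (K2). The bound $u_k\le C|x|^s$ gives convergence in $L^1_\omega$. In the second case this bound holds for $|x|\le c/r_k$, and the rest of the norm is $O(r_k^s)$. By Lemma~\ref{growth}, the limit $U$ is positive exactly on the limit epigraph, and $\I U=0$ there by (K1). The last assertion follows from the convergence of $u_k^{1/s}$ and of the graphs.

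Suppose that~\eqref{super} fails for $U$ at a point $y$, with a test function $\phi$. We replace $\phi$ by $(1-\sigma)\phi-|x-y|^2$, with $\sigma>0$ so small that still $H(D\phi(y))>1$. We extend it so that~\eqref{strict} holds. Let $G$ be the inverse of $t^s+t^{3s/2}$. Then $G(U)-\phi$ has a strict zero minimum at $y$ over a small closed ball. So $G(u_k)-\phi$ has minima $c_k\to0$ over this ball, at points $x_k\to y$.

With $\phi_k=\phi+c_k$, the function $(\phi_k)_+^s+(\phi_k)_+^{3s/2}$ touches $u_k$ from below at $x_k$ in this ball, and $0\le\phi_k(x_k)\to0$. By~\eqref{touch} and~\eqref{strict}, $\phi_k(x_k)=0$ for large $k$. Hence $x_k\in F(u_k)$ and $H(D\phi(x_k))\le1$, a contradiction.

For~\eqref{sub}, we use $(1+\sigma)\phi+|x-y|^2$ and the inverse $G$ of $t^s-t^{3s/2}$ near $0$, and we maximize $G(u_k)-\phi$ over the part of the ball that lies in $\overline\Omega_{u_k}$.
\end{proof}

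\begin{lema}\label{mono}
Let $U\in\Ff$.
\begin{itemize}
\item[(i)] If $\Omega_U+h\subset\Omega_U$, then $U(\cdot+h)\ge U$.
\item[(ii)] $U^{1/s}$ is Lipschitz in $\R^N$, and $\|U(\cdot+h)-U\|_\omega\le C|h|$ for $|h|\le1$.
\end{itemize}
\end{lema}

\begin{proof}
(i) By continuity, we may replace $h$ by $h+\sigma e_N$ with $\sigma>0$. Then $d(x+h)\ge\max\{d(x),c\sigma\}$ on $\overline\Omega_U$. By Lemma~\ref{growth},
$$
\Theta=\sup_{x\in\Omega_U}\frac{U(x)}{U(x+h)}
$$
is finite, and the quotient tends to $0$ as $d(x)\to0$. By (K2), rescaled, it tends to $1$ as $d(x)\to\infty$.

Suppose that $\Theta>1$, and take a maximizing sequence $x_k$. Then $d(x_k)$ stays in a compact subset of $(0,\infty)$. We translate a nearest free boundary point to the origin and use Lemma~\ref{compact}. We obtain $V\in\Ff$ such that $Y=\Theta V(\cdot+h)-V$ is nonnegative and vanishes at a point of $\Omega_V$. Near that point $\M^-Y\le0$, so~\eqref{touch} with $T=0$ gives $Y\equiv0$. But $Y(0)=\Theta V(h)>0$.

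(ii) If $h_N\ge\Lambda|h'|$ and $|h|$ is bounded, then (i) gives
$$
\|U(\cdot+h)-U\|_\omega=\int U(y)\big(\omega(y-h)-\omega(y)\big)dy\le C|h|.
$$
Every vector is a difference of two such vectors of comparable length, so the bound holds for all $|h|\le1$. By (K1) and (K2), $U$ is then $C$-Lipschitz near any $x\in\Omega_U$ with $|x|=d(x)=1$. By translation and scaling, $|DU|\le Cd^{s-1}$ in $\Omega_U$. With Lemma~\ref{growth}, this bounds the gradient of $U^{1/s}$.
\end{proof}

We now prove the strong maximum principle for the slope.

\begin{prop}\label{smp}
Let $U\in\Ff$ satisfy $\fl(U,0,1)\le\epsilon_0$. Let $e$ be a unit vector tangent to $F(U)$ at $0$, such that $\Omega_U+te\subset\Omega_U$ for all $t>0$. Then $U$ is invariant under translations in the direction $e$.
\end{prop}

\begin{proof}
Here constants may depend on $U$, but not on the small parameter $t>0$. Put $U_t=U(\cdot+te)$, so that $U_t\ge U$ by Lemma~\ref{mono}. Suppose that $U$ is not invariant. Testing the nonzero, nonnegative distribution $\partial_eU$ against a cutoff function, we get
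\begin{equation}\label{mass}
\|U_t-U\|_\omega\ge ct\quad\mbox{for small } t.
\end{equation}
Fix $0<\vartheta<\min\{s,1-s\}$ so small that
\begin{equation}\label{theta}
(1+\alpha)(1-\vartheta)-4\vartheta/\alpha>1,
\end{equation}
and let $\ell>0$ be small in terms of $\vartheta$. By Theorem~\ref{teo1}, after a rotation and a dilation we have $e=(e',0)$ and $\Omega_U\cap B_4=\{x_N>g(x')\}\cap B_4$. Here $g\in C^{1,\alpha}(\R^{N-1})$, $g(0)=0$, $Dg(0)=0$ and $|Dg|\le\ell$. Moreover, \eqref{expansion} holds at all free boundary points in $B_4$.

\emph{Step 1: two translates that cross.} In $B_3$, the free boundary of $U_t$ is the graph of $g_t=g(\cdot+te')$. The function $f=g-g_t$ is nonnegative for $|x'|\le2$, and $f(0)\le C_1t^{1+\alpha}$. Put
$$
\delta=2C_1t^{1+\alpha},
$$
and let $z'$ minimize $f+\delta|x'|$ over $|x'|\le2$. Then $|z'|\le1/2$ and, with $\lambda=f(z')$,
\begin{equation}\label{cross}
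0\le\lambda\le\delta,\qquad|Df(z')|\le\delta,\qquad g-\lambda\ge g_t-\delta|x'-z'|\quad\mbox{for }|x'|\le2.
\end{equation}
Let $V=U(\cdot+\lambda e_N)$. Its free boundary is locally the graph of $g-\lambda$, and it meets $F(U_t)$ at $z=(z',g_t(z'))$.

\emph{Step 2: a singular barrier.} We use the regularized distance of~\cite{L}. Let $\zeta$ be a standard mollifier on $\R^{N-1}$. If $\bar g$ is $2\ell$-Lipschitz, put $G(x',r)=\int\bar g(x'-ry')\zeta(y')dy'$. Then $|DG|+|r|\,|D^2G|\le C\ell$. Hence the equation $\rho=x_N-G(x',\rho)$ defines a function $\rho$ that has the sign of $x_N-\bar g(x')$, is comparable to it, and is $C\ell$-flat wherever it is positive.

Let $\rho$ and $\rho_*$ correspond in this way to $g_t$ and $g_t-2\delta|x'-z'|$. Both vanish at $z$. Define
$$
\Psi(x)=|x-z|^{1-2\vartheta}(\rho_*)_+^{s-1+\vartheta}+M(\rho_*)_+^{s-\vartheta}.
$$
Both exponents of $\rho_*$ lie in $(s-1,s)$. By Lemma~\ref{lemapower}(i) and (ii), for a large $M$ independent of $t$,
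$$
\M^+\Psi\le(C-cM)\rho_*^{-s-\vartheta}\le0\quad\mbox{in }\{\rho_*>0\}.
$$
The function $\Psi$ is nonnegative, lower semicontinuous and in $L^1_\omega$. Put
$$
Y=U_t-V+C_2\delta^{1-\vartheta}\Psi,\qquad\Oo=\{\rho>0\}\cap B_{1/2}(z).
$$
Since $\I U_t=0$ in $\Oo$ and $\I V\ge0$ in $\R^N$, we have $\M^-Y\le0$ in $\Oo$.

We claim that $Y\ge0$ in $B_1(z)\setminus\Oo$, for a large $C_2$ independent of $t$. There are two cases to check.

First, let $\rho(x)\le0$ and $V(x)>0$. By~\eqref{cross}, $g_t-\delta|x'-z'|<x_N\le g_t$. Hence $V(x)\le C(\delta|x'-z'|)^s$ and $0<\rho_*(x)\le C\delta|x'-z'|$. Therefore
$$
\delta^{1-\vartheta}\Psi(x)\ge c\,\delta^s|x'-z'|^{s-\vartheta}\ge cV(x).
$$

Second, let $\rho(x)>0$ and $|x-z|\ge1/2$. Put $w=U_t(x)^{1/s}$. By Lemma~\ref{growth}, $\rho_*(x)\le C(w+\delta)$. By Lemma~\ref{mono}, $V(x)^{1/s}\le U(x)^{1/s}+C\delta\le w+C\delta$. So~\eqref{elem} gives
$$
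V(x)-U_t(x)\le C\delta(w+\delta)^{s-1}\le C\delta^{1-\vartheta}(w+\delta)^{s-1+\vartheta}\le C\delta^{1-\vartheta}\Psi(x).
$$
This proves the claim.

\emph{Step 3: conclusion.} We have $Y\ge(U_t-U)-|V-U|$. By~\eqref{mass} and Lemma~\ref{mono}(ii),
$$
\|Y_-\|_\omega\le C\delta,\qquad\|Y_+\|_\omega\ge ct-C\delta.
$$
Since $\delta=o(t)$, Lemma~\ref{hopf} applies, centered at $z$ and with the choice~\eqref{Phi} for $\tau=s+\vartheta$. For $0<r<1/4$ it gives
$$
(U_t-V)(z+re_N)\ge ct\,r^{s+\vartheta}-C\delta^{1-\vartheta}r^{s-\vartheta}.
$$
On the other hand, $z+te$ and $z+\lambda e_N$ lie on $F(U)$, and by~\eqref{cross} the normals at these points differ by at most $C\delta$. The expansions~\eqref{expansion} at the two points give
$$
(U_t-V)(z+re_N)\le Cr^s(\delta+r^\alpha).
$$
Thus $t\le C\delta^{1-\vartheta}r^{-2\vartheta}+Cr^{\alpha-\vartheta}$. With $r=t^{2/\alpha}$, this becomes
$$
t\le Ct^{(1+\alpha)(1-\vartheta)-4\vartheta/\alpha}+Ct^{2-2\vartheta/\alpha}.
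$$
By~\eqref{theta}, both exponents exceed $1$. We reach a contradiction as $t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo2}:]
We first show that $\Ff$ contains only half-space solutions. We use point selection and dimension reduction, which are familiar tools from the theory of minimal surfaces.

If $U\in\Ff$ and $g_U$ is linear, then $U$ is a half-space solution by (K3) and~\eqref{super}--\eqref{sub}. Let $\Ff'$ be the set of elements of $\Ff$ that are not half-space solutions, and suppose that it is not empty. Let $j\ge0$ be the largest integer such that $\partial_1g_U,\dots,\partial_jg_U$ are constant for some $U\in\Ff'$. Then $j\le N-2$. Fix such a $U$, and let $\mu$ be the essential supremum of $\partial_{j+1}g_U$. Take $z_k\in F(U)$ such that $g_U$ is differentiable at $z_k'$ and $\partial_{j+1}g_U(z_k')\to\mu$.

A blow-up of $U$ at $z_k$ has a linear graph. By Lemma~\ref{compact}, $\fl(U,z_k,r)\le\epsilon_0r$ for some small $r$. This inequality cannot hold for arbitrarily large $r$. Otherwise~\eqref{expansion}, rescaled, would hold in $B_r(z_k)$ with a constant $Cr^{-\alpha}\to0$, and $U$ would be a half-space solution. So there is $r_k$ such that $U_k=U_{z_k,r_k}$ satisfies
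$$
\fl(U_k,0,1)\le\epsilon_0,\qquad\fl(U_k,0,2)>2\epsilon_0.
$$

By Lemma~\ref{compact}, a subsequence converges to some $V\in\Ff'$, and $\fl(V,0,1)\le\epsilon_0$. The derivatives $\partial_1g_V,\dots,\partial_jg_V$ are constant, and $\partial_{j+1}g_V\le\mu$ almost everywhere. The expansions~\eqref{expansion} of $U_k$ at $0$ are uniform in $k$, so the normals at $0$ converge, and $\partial_{j+1}g_V(0)=\mu$. Proposition~\ref{smp}, in the direction of $e_{j+1}+\mu e_N$, shows that $\partial_{j+1}g_V\equiv\mu$. This contradicts the choice of $j$. As $\Lambda$ is arbitrary, the global statement is proved.

Now let $u$ be as in the first statement, and let $z\in F(u)$. By Lemma~\ref{compact} and the global statement, some $u_{z,r}$ belongs to $\Ss(B_1,1)$ and satisfies~\eqref{flat}. We conclude by Theorem~\ref{teo1}.
\end{proof}

\section{Proof of Theorem~\ref{teo3}.}\label{sec3}

We construct the solution as the least supersolution, in the manner of~\cite{C}. Uniqueness follows from the classical dilation argument.

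\begin{proof}[Proof of Theorem~\ref{teo3}:]
Constants may now depend on $E$. Let $\Aa$ be the set of continuous, compactly supported $v:\R^N\to[0,1]$ such that $v=1$ on $E$, $\I v\le0$ in $\{v>0\}$, and~\eqref{super} holds on $\partial\{v>0\}$. The inequality $\I v\le0$ is automatic where $v=1$.

The class $\Aa$ contains $\min\{1,2(1-|x|^2/R^2)_+^s\}$ for large $R$, and it is closed under finite minima. By Lindel\"of's theorem, $u=\inf_{v\in\Aa}v$ is therefore the limit of a decreasing sequence $v_k\in\Aa$. If $v\in\Aa$, $y\in B_{r_0}$ and $0<t\le1$, then $v(y+t(\cdot-y))\in\Aa$. Hence
\begin{equation}\label{starshape}
u(x)\le u(y+t(x-y)).
\end{equation}

\emph{Step 1: behavior near $E$.} Since $E$ is star-shaped with respect to a ball, $|E\cap B_r(y)|\ge cr^N$ for $y\in E$ and $r\le1$. Given $v\in\Aa$, let $r=\dist(E,\{v=0\})$ be attained at $y\in E$. If $r\le1$, Lemma~\ref{hopf} gives $v\ge c(1-|x-y|^2/r^2)_+^s$. By~\eqref{super}, $r\ge r_1$ for some $r_1\in(0,1]$ independent of $v$.

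Next, fix any $y\in E$ and a small $\sigma>0$. We claim that $1-v\le4^{-\sigma k}$ in $B_{4^{-k}r_1}(y)$ for all $k\ge0$. If this holds up to $k$, put
$$
Y(x)=1-4^{\sigma k}(1-v)(y+4^{-k}r_1x).
$$
Then $Y\ge0$ and $\M^-Y\le0$ in $B_1$. Also $\|Y_+\|_\omega\ge c$, and $Y_-\le(4|x|)^\sigma-1$ for $|x|\ge1$. For small $\sigma$, Lemma~\ref{hopf} gives $Y\ge c\ge1-4^{-\sigma}$ in $B_{1/4}$, which is the claim for $k+1$. Thus $1-u\le C\dist(\cdot,E)^\sigma$.

Let $\Omega$ be the interior of $\{u>0\}$. It is bounded and contains $E$. By~\eqref{starshape}, it is star-shaped with respect to $B_{r_0}$, and $\{u>0\}\subset\overline\Omega$. So $\Omega$ is a Lipschitz domain, and $t\overline\Omega\subset\Omega$ for $0<t<1$.

\emph{Step 2: the equation.} Let $B\Subset\Omega\setminus E$ be a ball. Let $\tilde v_k$ solve $\I\tilde v_k=0$ in $B$, with $\tilde v_k=v_k$ outside. By (K1) and~\eqref{touch}, $0<\tilde v_k\le v_k$ in $B$. It follows that $\tilde v_k\in\Aa$, and so $\tilde v_k\to u$. By (K2) and (K1), $u$ is continuous in $B$ and $\I u=0$ there. With Step 1, $u$ is continuous in $\Omega$.

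\emph{Step 3: condition~\eqref{super} and continuity.} Suppose that $\phi_0$ violates~\eqref{super} for $u$ at $z\in\partial\Omega$. Take $\phi=(1-\sigma)\phi_0-|x-z|^2$ and $G$ as in the proof of Lemma~\ref{compact}. In a small closed ball centered at $z$,
$$
G(v_k)-\phi\ge G\big((\phi_0)_+^s\big)-\phi,
$$
and the right-hand side is continuous, and positive except at $z$. Since $u$ has zeros arbitrarily close to $z$, the minima of $G(v_k)-\phi$ tend to $0$, and the minimum points tend to $z$. We get a contradiction as in that proof.

The upper bound in Lemma~\ref{growth} used only the equation, lower semicontinuity and~\eqref{super}. We apply that argument to $u\mathbf 1_\Omega$, which equals $u$ almost everywhere. It gives $u\le C\dist(\cdot,\partial\Omega)^s$ in $\Omega$, near $\partial\Omega$. For $z\in\partial\Omega$, \eqref{starshape} then yields $u(z)\le u(tz)\to0$ as $t\to1^-$. So $u$ is continuous in $\R^N$, $\{u>0\}=\Omega$, and $u\in\Aa$.

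\emph{Step 4: condition~\eqref{sub}.} Suppose that $\phi_0$ violates~\eqref{sub} at $z\in\partial\Omega$. Let $\phi=(1+\sigma)\phi_0+|x-z|^2$, extended so that~\eqref{strict} holds, and let $G$ be the inverse of $t^s-t^{3s/2}$ near $0$. For small $\sigma$, there is a small closed ball $B$ centered at $z$ and disjoint from $E$, such that $0<H(D\phi)<1$ in $B$ and $G(u)<\phi$ in $(\overline\Omega\cap B)\setminus\{z\}$. For $\epsilon>0$, put
$$
T=(\phi-\epsilon)_+^s-(\phi-\epsilon)_+^{3s/2},\qquad v=\left\{\begin{array}{ll}\min\{u,T\}&\mbox{in } B,\\ u&\mbox{outside } B.\end{array}\right.
$$
As $\epsilon\to0$, the set $\{v<u\}$ shrinks to $z$. In particular, $v$ is continuous for small $\epsilon$.

We check that $v\in\Aa$. At points where $v=u$, both conditions are inherited from $u$, because $v\le u$ everywhere. At points where $0<v<u$, we use that $v\le T$ in $B$. By~\eqref{strict}, $\I v\le\M^+T+C<0$ there, if $\epsilon$ is small. Finally, let $0=v(x)<u(x)$, and let $\tilde\phi$ be a test function for~\eqref{super} at $x$. Then $\tilde\phi_+\le(\phi-\epsilon)_+$ near $x$, and both sides vanish at $x$. So $D\tilde\phi(x)=\theta D\phi(x)$ with $0<\theta\le1$, and $H(D\tilde\phi(x))<1$.

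Thus $v\in\Aa$. But $v$ vanishes near $z$, which contradicts $v\ge u$. We conclude that $u\in\Ss(\R^N\setminus E,0)$. Theorem~\ref{teo2} gives the regularity of $\partial\Omega$ and the pointwise boundary condition.

\emph{Step 5: uniqueness.} Let $\tilde u$ be a solution as in the last sentence of the theorem. Then $\tilde u\in\Aa$, so $u\le\tilde u$. Let $t\le1$ be the largest number such that $\{\tilde u>0\}\subset t^{-1}\Omega$. Comparison in $\{\tilde u>0\}\setminus E$, by (K1) and~\eqref{touch}, gives $\tilde u\le u(t\,\cdot)$.

If $t<1$, the free boundaries of these two functions have a common point. The expansions of Theorem~\ref{teo2} at that point give vectors with $H(p)=H(q)=1$ and $(p\cdot x)_+\le t(q\cdot x)_+$ for all $x$. Then $p=\theta q$ with $0<\theta\le t<1$, which is impossible. Hence $t=1$ and $\tilde u=u$.
\end{proof}

\begin{remark}
Lemma~\ref{hopf} uses the long jumps of the operator in an essential way. For this reason our constants are not uniform as $s\to1$. The exponent $\alpha$ is small, and we make no claim about higher regularity, or about free boundaries that are neither flat nor Lipschitz.
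\end{remark}

\end{document}
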